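\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bS}{\mathbf{S}}

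\begin{document}
\title[Collisions of wave-corpuscles]{Elastic collisions of wave-corpuscles and the Boltzmann equation for a nonlinear Schr\"odinger field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35Q55; 35Q51; 35Q70; 35Q20; 82C40}
\keywords{Nonlinear Schr\"odinger equation, soliton collision, Newton's law, hard spheres, Boltzmann equation}

\begin{abstract}
We derive the classical mechanics of colliding charged particles from a single nonlinear Schr\"odinger field in three dimensions. The particles are stable solitons with fixed, close, generic frequencies and with speeds of order $\eps$. We prove that they stay localized, and that on the length scale $\ln(1/\eps)$ their centers converge to hard spheres which obey Newton's equations with the Coulomb forces and collide elastically. This holds for any number of solitons and collisions and for arbitrary phases, provided that the mass $M(\omega)$ of a soliton satisfies $2\omega M'>M$. Under the opposite inequality the statement is false. As a consequence, a dilute gas of solitons of the cubic-quintic Schr\"odinger equation obeys, in an iterated limit, the Boltzmann equation for hard spheres.
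\end{abstract}

\maketitle

\section{Introduction}

The classical mechanics of particles rests on two laws: Newton's equation, which acts between collisions, and the law of impact. In a theory where particles are localized waves neither law can be postulated. Both have to follow from the field equation, and so does the very fact that the waves stay localized.

Babin and Figotin \cite{BF} proposed a theory of this kind for electric charges. A charge is a \emph{wave-corpuscle}, that is a soliton of a nonlinear Schr\"odinger equation (NLS) coupled to the Coulomb field. They showed that the centers of the charges converge to Newtonian trajectories \emph{if} the wave functions remain localized. In their derivation every charge has a field of its own, and the trajectories are assumed to stay apart. For one soliton in a slowly varying external field, localization and Newton's law were proved in \cite{BJ}, \cite{FGJS} and, in a relativistic model, in \cite{LS}.

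Much less is known when solitons of the same non-integrable field meet. Very fast solitons pass through each other \cite{AFS}. In one dimension there are results on the collision of a large soliton with a small one \cite{Per}, and on the slow interaction of two identical solitons under a reflection symmetry which locks their phases \cite{HL}, \cite{Mou}; see \cite{MM} for the quartic KdV equation. Formal theory for nearly identical solitons \cite{KS} predicts a sensitive, even fractal, dependence on the phases \cite{ZY}. The kinetic theory of soliton gases \cite{El} relies on integrability. We know of no previous rigorous description of slow collisions of NLS solitons in several dimensions without symmetry, and of no derivation of a kinetic equation for solitons of a non-integrable wave equation.

Here we obtain both laws of mechanics, together with localization, from one scalar field in $\R^3$. The key is that the solitons have \emph{different} frequencies. The phase-dependent force then averages out, and what remains is a steep central force whose sign we compute. If it is repulsive, the solitons become charged hard spheres. To prove this we control the solution for times which are exponentially long in the distance between the solitons. We use no spectral assumptions beyond the usual conditions for orbital stability.

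In the rest of this Introduction we describe the field equation and the nonlinearity. Section \ref{S:res} gives a heuristic argument and states the results. Section \ref{S:lin} treats the linearization at one corpuscle, Section \ref{S:app} constructs multiharmonic approximate solutions, and Section \ref{S:loc} proves localization. In Section \ref{S:lim} we pass to hard spheres and then, using the theorem of Deng, Hani and Ma \cite{DHM}, to the Boltzmann equation.

\subsection{Lagrangian and field equation}

Let $\eps>0$ be the typical speed of the corpuscles, and let
\[
L=\ln(1/\eps)
\]
be the macroscopic unit of length. We consider one complex field $\psi(t,x)$, $x\in\R^3$, with the Lagrangian
\begin{multline*}
\int\Big[\operatorname{Im}(\psi\,\partial_t\bar\psi)-|\nabla\psi|^2-G(|\psi|^2)-\eps^2\varphi_{\rm ex}(x/L)|\psi|^2\Big]\dd x\\
-\frac{k_{\rm C}\eps^2L}{2}\iint\frac{|\psi(x)|^2|\psi(y)|^2}{|x-y|}\,\dd x\,\dd y .
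\end{multline*}
Here $k_{\rm C}\in\R$, and $\varphi_{\rm ex}$ is a real smooth function, bounded with all its derivatives. The field equation is
\begin{gather}
\ii\partial_t\psi+\nabla^2\psi+g(\psi)=\varphi[\psi]\psi,\qquad g(\psi)=-G'(|\psi|^2)\psi, \label{NLS}\\
\varphi[\psi]=\eps^2\varphi_{\rm ex}(x/L)+k_{\rm C}\eps^2L\,|x|^{-1}*|\psi|^2. \notag
\end{gather}
The scaling makes the electric energy at distances of order $L$ comparable with the kinetic energy. The case $\varphi_{\rm ex}=0$, $k_{\rm C}=0$ is included. Then \eqref{NLS} is the usual NLS, and $\eps$ enters only through the initial data.

\subsection{The nonlinearity, its properties and an example}\label{S:non}

We assume that $G$ is smooth on $[0,\infty)$ and $G'(0)=0$. Thus $g(u)=g_3|u|^2u+O(|u|^5)$ with $g_3=-G''(0)$. We also assume that for $\omega$ near some $\omega_*>0$ the equilibrium equation
\[
-\nabla^2Q_\omega+\omega Q_\omega=g(Q_\omega)
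\]
has a smooth family of positive radial solutions $Q_\omega\in H^2$ with the following standard properties:
\begin{itemize}
\item[(i)] the operator $\cL_+=-\nabla^2+\omega+G'(Q_\omega^2)+2G''(Q_\omega^2)Q_\omega^2$ has exactly one negative eigenvalue, and its kernel is spanned by the components of $\nabla Q_\omega$;
\item[(ii)] the mass $M(\omega)=\int Q_\omega^2$ satisfies $M'(\omega)>0$.
\end{itemize}
These assumptions are in force throughout. With $\kappa=\sqrt\omega$ one has, as $r\to\infty$,
\begin{equation}
Q_\omega(r)\sim \mathsf c_\omega\frac{\ee^{-\kappa r}}{r},\qquad Q_\omega'\sim-\kappa Q_\omega,\qquad
4\pi \mathsf c_\omega=\int g(Q_\omega)\,\ee^{\kappa y_1}\dd y>0, \label{tail}
\end{equation}
see \cite{GNN}; the formula for $\mathsf c_\omega$ follows from $Q_\omega=(\omega-\nabla^2)^{-1}g(Q_\omega)$. All derivatives of $Q_\omega$ in $y$ and $\omega$ decay at every exponential rate less than $\kappa$. The decisive condition is
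\begin{equation}
2\omega_*M'(\omega_*)>M(\omega_*). \label{rep}
\end{equation}

\textbf{Example.} Let $g(\psi)=|\psi|^2\psi-|\psi|^4\psi$. By \cite[Theorems 2 and 4]{LRN}, for $0<\omega<3/16$ the positive radial solution is unique, the kernel of $\cL_+$ is as in (i), and $(3/16-\omega)M'/M\to3$ as $\omega\to3/16$. By uniqueness, $Q_\omega$ is the minimizer under one constraint constructed in \cite{BL}, so $\cL_+$ has exactly one negative eigenvalue. Hence (i), (ii) and \eqref{rep} hold for every $\omega_*<3/16$ close to $3/16$.

\section{Corpuscles in the regime of slow collisions}\label{S:res}

\subsection{Hard spheres as an approximation}

We begin with a heuristic argument, which is not used in the proofs. Two corpuscles at distance $r$ have an interaction energy of order $\ee^{-\kappa r}\cos(\theta_1-\theta_2)$, and the phase difference rotates with the frequency $\nu=\omega_1-\omega_2$. This produces a rapid oscillation of the momenta and a rapid exchange of mass. The energy is convex in the momentum, with second derivative $2/M$, and concave in the mass, with second derivative $-1/M'$. Kapitza's averaging rule \cite[\S30]{LL} therefore suggests an effective potential proportional to
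\[
\frac1{\nu^2}\Big(\frac{2\omega}{M}-\frac1{M'}\Big)\ee^{-2\kappa r}.
\]
It is repulsive under \eqref{rep}. The same combination appears in the formal one-dimensional equations of \cite{ZY}, and it vanishes for the integrable cubic equation on the line. A particle with kinetic energy $\eps^2$ is stopped by such a potential at $r\approx L/\kappa$, within a layer of width $O(1)$. On the scale $L$ this is a hard wall.

Given frequencies $\omega_1,\dots,\omega_N$, we accordingly set
\begin{gather*}
M_j=M(\omega_j),\qquad \kappa_{jk}=\min(\omega_j,\omega_k)^{1/2},\qquad d_{jk}=1/\kappa_{jk},\\
\cU(X)=\sum_jM_j\varphi_{\rm ex}(X_j)+k_{\rm C}\sum_{j<k}\frac{M_jM_k}{|X_j-X_k|}.
\end{gather*}
A \emph{hard-sphere trajectory} $(X(\tau),V(\tau))$ satisfies $|X_j-X_k|\ge d_{jk}$ and, between contacts, Newton's equations
\begin{equation}
\frac{\dd X_j}{\dd\tau}=V_j,\qquad \frac{M_j}2\frac{\dd V_j}{\dd\tau}=-\nabla_{X_j}\cU. \label{Newt}
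\end{equation}
At a contact the two particles receive opposite nonzero impulses along their line of centers which conserve the kinetic energy. We call a trajectory \emph{regular} on $[0,\tau_*]$ if it has finitely many collision times, all in $(0,\tau_*)$, and at each of them exactly one pair is in contact, with nonzero normal relative velocity.

\subsection{Newton's law and the law of impact}

We call the frequencies \emph{nonresonant} if
\begin{equation}
\sum_jn_j\omega_j\ne0\quad\text{for all } n\in\mathbb Z^N\text{ with }\sum_jn_j=0,\quad 0<\sum_j|n_j|\le18. \label{nonres}
\end{equation}
This excludes finitely many hyperplanes, and for $N=2$ it means $\omega_1\neq\omega_2$. To a mechanical state $(X^0,V^0)$ and phases $\theta_j^0$ we assign the field
\begin{equation}
\Psi_\eps(x)=\sum_{j=1}^N\ee^{\ii\theta_j^0+\ii\eps V_j^0\cdot(x-LX_j^0)/2}\,Q_{\omega_j}(x-LX_j^0). \label{data}
\end{equation}
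Velocities can be read off the field itself. Fix a smooth function $0\le\chi\le1$ which equals $1$ for $|X|\le\frac14\omega_*^{-1/2}$ and $0$ for $|X|\ge\frac12\omega_*^{-1/2}$, and put
\[
\mathsf v(t,x)=\frac{2\int\chi((x-y)/L)\operatorname{Im}(\bar\psi\nabla\psi)(t,y)\,\dd y}{\int\chi((x-y)/L)\,|\psi(t,y)|^2\,\dd y},
\]
with $\mathsf v=0$ where the denominator vanishes.

\begin{theorem}\label{Th:main}
Assume \eqref{rep}. There is $\delta_0>0$, depending only on $G$ and the family $Q_\omega$, with the following property. Let $\omega_1,\dots,\omega_N$ be nonresonant, $|\omega_j-\omega_*|<\delta_0$, and let $(X,V)$ be a regular hard-sphere trajectory on $[0,\tau_*]$ starting at $(X^0,V^0)$. Fix $c_0,C_0>0$, and let
\begin{equation}
\|\psi(0)-\Psi_\eps\|_{L^2}\le\eps^{1+c_0},\qquad\|\psi(0)\|_{H^2}\le C_0. \label{close}
\end{equation}
Then for small $\eps$ the $H^2$ solution of \eqref{NLS} exists for $0\le t\le L\tau_*/\eps$, and there are $C^1$ functions $x_j(t),\theta_j(t)$ such that the following holds as $\eps\to0$, for any choice of the initial phases.
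\begin{itemize}
\item[(i)] The difference $\psi(t)-\sum_j\ee^{\ii\theta_j(t)}Q_{\omega_j}(\cdot-x_j(t))$ is $O(\eps)$ in $L^2$ and $o(1)$ in $H^1$, uniformly in $t$.
\item[(ii)] $L^{-1}x_j(L\tau/\eps)\to X_j(\tau)$ uniformly on $[0,\tau_*]$, and $\eps^{-1}\dot x_j(L\tau/\eps)\to V_j(\tau)$ locally uniformly away from the collision times.
\item[(iii)] If $\tau$ is not a collision time and $t=L\tau/\eps$, then for every bounded continuous $\phi$
\[
\int\phi\Big(\frac xL,\frac{\mathsf v(t,x)}\eps\Big)|\psi(t,x)|^2\,\dd x\to\sum_jM_j\,\phi(X_j(\tau),V_j(\tau)).
\]
\end{itemize}
\end{theorem}

Condition \eqref{rep} is sharp, up to the case of equality.

\begin{theorem}\label{Th:sharp}
Assume $2\omega_*M'(\omega_*)<M(\omega_*)$, $\varphi_{\rm ex}=0$, $k_{\rm C}=0$ and $N=2$. Let $\omega_1\ne\omega_2$ be close to $\omega_*$, let $|X_1^0-X_2^0|>d_{12}$, and let $V^0_1-V^0_2$ be a negative multiple of $X_1^0-X_2^0$. Assume \eqref{close}. Then there is $c_2>0$ such that for small $\eps$ the solution stays $o(1)$-close in $H^1$ to a sum of two solitons up to a time at which $|x_1-x_2|=(1-c_2)d_{12}L$.
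\end{theorem}

\subsection{A dilute gas of corpuscles}

Now let $\varphi_{\rm ex}=0$ and $k_{\rm C}=0$. Let $f(\mathsf t,Y,V)$, $0\le\mathsf t\le\mathsf t_*$, solve the Boltzmann equation
\begin{equation}
(\partial_{\mathsf t}+V\cdot\nabla_Y)f=\int_{\R^3}\int_{S^2}((V-V_1)\cdot n)_+\big[f(V')f(V_1')-f(V)f(V_1)\big]\dd n\,\dd V_1, \label{Bol}
\end{equation}
where $V'=V-((V-V_1)\cdot n)n$ and $V_1'=V_1+((V-V_1)\cdot n)n$. We assume that $f_0=f(0)$ is a probability density and that for some $\beta>0$
\begin{equation}
\sup \ee^{\beta|V|^2}|f|<\infty,\qquad\sum_{k\in\mathbb Z^3}\ \sup_{|Y-k|\le1,\,V}\ee^{\beta|V|^2}(|f_0|+|\nabla_Yf_0|)<\infty. \label{Bolhyp}
\end{equation}
For a small $\mathsf d>0$ we draw $N$ and $(Y_j,V_j^0)_{j\le N}$ from the grand canonical ensemble, whose density is proportional to
\[
\frac{\mathsf d^{-2N}}{N!}\prod_jf_0(Y_j,V^0_j)\prod_{j<k}\mathbf 1_{|Y_j-Y_k|>\mathsf d}.
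\]
Independently, we draw the $\omega_j$ uniformly from $(\omega_*-\delta,\omega_*+\delta)$ and the $\theta_j^0$ uniformly from $[0,2\pi)$. Let $\ell=L/(\mathsf d\sqrt{\omega_*})$, and let $\psi$ solve \eqref{NLS} with the initial value \eqref{data}, where $LX_j^0=\ell Y_j$.

\begin{theorem}\label{Th:Bol}
Assume \eqref{rep} and \eqref{Bolhyp}. Fix $\mathsf t\in[0,\mathsf t_*]$, a bounded continuous $\phi$ and $\varsigma>0$. Let $\mathsf P$ be the probability that $\psi$ exists up to the time $t=\ell\mathsf t/\eps$ and
\[
\bigg|\frac{\mathsf d^2}{M(\omega_*)}\int\phi\Big(\frac x\ell,\frac{\mathsf v(t,x)}\eps\Big)|\psi(t,x)|^2\dd x-\iint\phi\,f(\mathsf t)\,\dd Y\dd V\bigg|<\varsigma .
\]
Then $\lim_{\mathsf d\to0}\liminf_{\delta\to0}\liminf_{\eps\to0}\mathsf P=1$.
\end{theorem}

By the Example, this applies to the equation $\ii\partial_t\psi+\nabla^2\psi+|\psi|^2\psi-|\psi|^4\psi=0$.

In the proofs we take $\omega_*=1$, which is achieved by rescaling $x$ and $t$. We write $\|\cdot\|$ for the $L^2$ norm and $\la u,v\ra=\operatorname{Re}\int u\bar v$. From Section \ref{S:app} on, constants in $\lesssim$ and $O(\cdot)$ may depend on all the fixed data, including the frequencies, but not on $\eps$.

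\section{Linearization at a single corpuscle}\label{S:lin}

Let $\omega$ be near $1$, $Q=Q_\omega$ and $\Lambda=\omega-\nabla^2$. The real-linear derivative of $g$ is $g'(Q)u=au+b\bar u$, where
\[
b=-G''(Q^2)Q^2,\qquad a=b-G'(Q^2)=2g_3Q^2+O(Q^4).
\]
The linearized equation is $\ii\partial_tu=\cH u$ with $\cH=\Lambda-g'(Q)$. The operator $\cH$ acts on real and imaginary parts as $\cL_\pm=\Lambda-a\mp b$, and
\begin{equation}
\cL_-Q=0,\quad\cL_+\nabla Q=0,\quad\cL_+\partial_\omega Q=-Q,\quad\cL_-(yQ)=-2\nabla Q. \label{null}
\end{equation}
Let $\cZ$ be the real span of the eight functions $\ii Q$, $\nabla Q$, $\partial_\omega Q$, $\ii yQ$. The first four span $\ker\cH$. The space $\cZ$ is invariant under $\ii\cH$, and the form $\la u,\ii v\ra$ is nondegenerate on it because $M,M'\neq0$. Let $P$ be the projection onto $\cZ$ along $\{u:\la u,\ii Z\ra=0\text{ for all }Z\in\cZ\}$. It commutes with $\ii\cH$. Under our assumptions,
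\begin{equation}
\la\cH u,u\ra\gtrsim\|u\|_{H^1}^2\quad\text{if }Pu=0, \label{Wein}
\end{equation}
see \cite{Wei}, \cite{FGJS}.

We complexify by means of $\vec u=(u,\bar u)$. On $L^2(\R^3;\mathbb C^2)$, with the Hermitian product $(\cdot,\cdot)$, put
\[
\sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
\bG=\begin{pmatrix}a&b\\b&a\end{pmatrix},\quad
\bL(\nu)=\Lambda+\nu\sigma-\bG,\quad \bH=\sigma\bL(0).
\]
The linearized equation becomes $\ii\partial_t\vec u=\bH\vec u$. The complexification $\bP$ of $P$ commutes with $\bH$, and $\bH^2\bP=0$, $\sigma\bP=\bP^*\sigma$, $\sigma\bH=\bH^*\sigma$.

\begin{lemma}\label{L:res}
There is $\gamma\in(0,\frac12)$ such that, uniformly for $\omega$ near $1$, the function $(\bH-\zeta)^{-1}(1-\bP)$ is analytic and $O((1+|\zeta|)^{-1})$ for $|\operatorname{Re}\zeta|\le\gamma$. In particular $\bL(\nu):H^2\to L^2$ is invertible for real $0<|\nu|\le\gamma$, and $\bL(\nu)^{-1}$ has a pole of order at most two at $\nu=0$.
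\end{lemma}

\begin{proof}
If $|\operatorname{Re}\zeta|<\omega$, then $\bH-\zeta$ is Fredholm of index zero on $\ker\bP$. If $\bH v=\zeta v$ with $0\ne v\in\ker\bP$, then \eqref{Wein} gives $0<(\bL(0)v,v)=\zeta(\sigma v,v)$, so $\zeta$ is real and nonzero. Thus the restriction of $\bH$ to $\ker\bP$ has no spectrum on the imaginary axis. For large $|\operatorname{Im}\zeta|$ the Neumann series gives the bound, and for the remaining $\zeta$ we use compactness. Finally, $\bL(\nu)=\sigma(\bH+\nu)$.
\end{proof}

\subsection{A conserved form at the level of the mass}

The usual Lyapunov function for several solitons \cite{MMT} glues the forms $\la\cH u,u\ra$ together by cutoffs. Since the frequencies differ, the cutoffs produce a growth rate of order $1/L$, which is too large for times of order $L/\eps$. We use instead a conserved form which equals $\|u\|^2$ far from the soliton, whatever its frequency and velocity. It is the classical counterpart of the number of Bogoliubov quasiparticles \cite{Bog}. Fix $\alpha\in(1,\sqrt{1+\gamma})$.

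\begin{lemma}\label{L:N}
For $\omega$ near $1$ there is a bounded symmetric real-linear operator $\cN=1-P+J$ on $L^2$, of class $C^1$ in $\omega$, such that
\begin{itemize}
\item[(i)] $\ee^{\alpha|y|}J$ and $\nabla J$ are bounded on $L^2$;
\item[(ii)] $\cN\cZ=0$ and $\la\cN u,u\ra\gtrsim\|(1-P)u\|^2$;
\item[(iii)] $\la\cN u,u\ra$ is conserved by the equation $\ii\partial_tu=\cH u$.
\end{itemize}
\end{lemma}

\begin{proof}
Define, as a strong limit,
\[
\bS=\lim_{R\to\infty}\frac1\pi\int_{-R}^R(\bH-\ii s)^{-1}(1-\bP)\,\dd s .
\]
We have $(\bH-\zeta)^{-1}=(\sigma\Lambda-\zeta)^{-1}+(\sigma\Lambda-\zeta)^{-1}\sigma\bG(\bH-\zeta)^{-1}$. The first term contributes $\sigma(1-\bP)$, and the second gives a norm convergent integral. Combining $s$ with $-s$ we obtain
\begin{equation}
(\sigma\bS v,v)=\frac2\pi\int_0^\infty(\bL(0)v_s,v_s)\,\dd s,\qquad v_s=(\bH-\ii s)^{-1}(1-\bP)v. \label{Spos}
\end{equation}
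Hence $\sigma\bS$ is Hermitian, and by \eqref{Wein} it is nonnegative with kernel $\operatorname{Ran}\bP$. The conjugation $(v_1,v_2)\mapsto(\bar v_2,\bar v_1)$ anticommutes with $\sigma$, $\bH$ and $\bS$. Therefore $\sigma\bS\vec u=\overrightarrow{\cN u}$ for a symmetric real-linear operator $\cN$. Property (iii) holds because $\bS$ commutes with $\bH$ and the flow preserves $(\sigma\cdot,\cdot)$.

Taking the first component we find $\cN=1-P+J$, where
\[
Ju=\frac1\pi\int_\R(\Lambda-\zeta)^{-1}\big[\bG(\bH-\zeta)^{-1}(1-\bP)\vec u\,\big]_1\,\dd s,\qquad\zeta=\ii s.
\]
By Lemma \ref{L:res} we may move the contour to $\zeta=-\gamma+\ii s$. There the kernel of $(\Lambda-\zeta)^{-1}$ is $\ee^{-k|y|}/(4\pi|y|)$, with $\operatorname{Re}k\ge\sqrt{\omega+\gamma}>\alpha$ and $\operatorname{Re}k\asymp|k|\asymp(1+|s|)^{1/2}$. By Young's inequality,
\[
\|\ee^{\alpha|y|}(\Lambda-\zeta)^{-1}\ee^{-\alpha|y|}\|\lesssim(1+|s|)^{-1},\qquad\|\nabla(\Lambda-\zeta)^{-1}\|\lesssim(1+|s|)^{-1/2}.
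\]
Since $\ee^{\alpha|y|}\bG$ is bounded, (i) follows. The resolvent identity allows us to differentiate the integral in $\omega$. By (i), $\cN-1$ is compact. As $\cN$ is nonnegative with kernel $\cZ$, we obtain (ii).
\end{proof}

It will be essential that $\alpha$ exceeds the decay rate of the solitons.

\subsection{The averaged pair potential}

Let $\omega'\ne\omega$ both be near $1$, and let $e$ be the first coordinate vector. Put
\begin{gather}
\mathbf T=\bG+\bG\,\bL(\omega'-\omega)^{-1}\bG,\quad u_r=(Q_{\omega'}(y-re),0),\quad I_{\omega,\omega'}(r)=(\mathbf Tu_r,u_r),\notag\\
W_{\omega,\omega'}(r)=-I_{\omega,\omega'}(r)-I_{\omega',\omega}(r)+2g_3\int Q_\omega^2(y)\,Q^2_{\omega'}(y-re)\,\dd y. \label{W}
\end{gather}
The symmetric operator $\mathbf T$ describes the scattering of the tail of one corpuscle by the other. A related second order interaction was used in \cite{MN} for a one-dimensional system of two cubic equations.

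\begin{lemma}\label{L:W}
Suppose that $2M'(1)\ne M(1)$. If $\omega'<\omega$ are close enough to $1$, and $\kappa'=\sqrt{\omega'}$, then
\[
W_{\omega,\omega'}(r)\sim C_*\,r^{-2}\ee^{-2\kappa'r},\qquad W'_{\omega,\omega'}(r)\sim-2\kappa'W_{\omega,\omega'}(r)\qquad(r\to\infty),
\]
where $C_*=C_*(\omega,\omega')$ is nonzero and has the sign of $2M'(1)-M(1)$.
\end{lemma}

\begin{proof}
Divide $u_r$ and $\partial_ru_r$ by $\mathsf c_{\omega'}\ee^{-\kappa'r}/r$. By \eqref{tail} the quotients are $O((1+|y|)\ee^{\kappa'|y|})$ and converge pointwise to $u_\infty=(\ee^{\kappa'y_1},0)$ and $-\kappa'u_\infty$. Since $|\bG|\lesssim\ee^{-2\kappa|y|}(1+|y|)^{-2}$ and $\kappa>\kappa'$, dominated convergence gives
\[
I_{\omega,\omega'}(r)=(\Theta+o(1))\,\mathsf c_{\omega'}^2r^{-2}\ee^{-2\kappa'r},\qquad\Theta=(\mathbf Tu_\infty,u_\infty),
\]
and the corresponding formula for the derivative. The sum of the other two terms in \eqref{W} is $O(\ee^{-2\kappa r})$ together with its derivative, because $a-2g_3Q^2=O(Q^4)$ and $2\kappa'>\kappa$. It remains to find the sign of $\Theta$ for small $\nu=\omega'-\omega$.

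The bound on $\bG$ gives $(\bG u_\infty,u_\infty)=O(1/|\nu|)$. In the variables $v_\pm=(v_1\pm v_2)/\sqrt2$ the equation $\bL(\nu)v=s$ reads
\[
\cL_+v_++\nu v_-=s_+,\qquad\cL_-v_-+\nu v_+=s_-.
\]
For a fixed real $s$ we insert the Laurent series of $v$ and use \eqref{null}. The coefficients of $\nu^{-2}$ in $v_+,v_-$ have the form $\vartheta\cdot\nabla Q$ and $\vartheta_0Q$. Those of $\nu^{-1}$ are then $\vartheta_0\partial_\omega Q$ and $\frac12\vartheta\cdot yQ$, modulo $\ker\cL_+$ and $\ker\cL_-$. Solvability at order $\nu^0$ requires $-\vartheta M/4=\la s_+,\nabla Q\ra$ and $\vartheta_0M'/2=\la s_-,Q\ra$. Thus, uniformly in $\omega$,
\[
\nu^2(\bL(\nu)^{-1}s,s)=-\frac4M|\la s_+,\nabla Q\ra|^2+\frac2{M'}\la s_-,Q\ra^2+O(|\nu|\,\|s\|^2).
\]
Now take $s=\bG u_\infty$. Then $s_\pm=(a\pm b)\ee^{\kappa y_1}/\sqrt2+O_{L^2}(|\nu|)$. Since $(a-b)Q=g(Q)$ and $(a+b)\nabla Q=\nabla g(Q)$, formula \eqref{tail} yields
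\[
\nu^2\Theta=(4\pi\mathsf c_\omega)^2\Big(\frac1{M'}-\frac{2\omega}M\Big)+O(|\nu|).
\]
This proves the lemma with $C_*=-\Theta\mathsf c_{\omega'}^2$.
\end{proof}

We now fix $\delta_0\le\min(10^{-3},\gamma/18)$ so small that $\sqrt{1+\delta_0}<\alpha$ and the above lemmas hold for frequencies within $\delta_0$ of $1$. We write $W_{jk}=W_{\omega_j,\omega_k}$.

\section{Multiharmonic approximate solutions for many corpuscles}\label{S:app}

The corpuscles are described by parameters $z=(x_j,p_j,\lambda_j,\theta_j)_{j\le N}$, where $\lambda_j$ is a variable frequency close to the fixed $\omega_j$. We set
\begin{gather*}
T_ju(x)=\ee^{\ii\theta_j+\ii p_j\cdot(x-x_j)}u(x-x_j),\qquad R_j=T_jQ_{\lambda_j},\\
Q_j=Q_{\omega_j}(\cdot-x_j),\quad R_j^0=\ee^{\ii\theta_j}Q_j,\quad r_{jk}=|x_j-x_k|,\quad q=\sum_{j<k}\frac{\ee^{-\kappa_{jk}r_{jk}}}{r_{jk}}.
\end{gather*}
The objects $a_j,b_j,\bG_j,\bL_j,\cH_j$ are those of Section \ref{S:lin} for $Q_j$. The free motion is the vector field
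\[
\cX_0=\sum_j\big(2p_j\cdot\partial_{x_j}+(\lambda_j+|p_j|^2)\partial_{\theta_j}\big),\qquad(\ii\cX_0+\nabla^2)R_j+g(R_j)=0.
\]
Let $\mu=\eps^{0.98}$. We call $z$ \emph{admissible} if
\[
|p_j|<\mu,\qquad|\lambda_j-\omega_j|<\mu,\qquad r_{jk}>0.99L .
\]

\begin{proposition}\label{P:app}
For small $\eps$ there are a function $U(z)\in H^2$ and a vector field $\cX=\cX_0+\sum_j(F_j\cdot\partial_{p_j}+\Omega_j\partial_{\lambda_j})$, smooth on the admissible set, such that
\begin{gather}
\Big\|U-\sum_jR_j\Big\|_{H^2}\lesssim q+\eps^{1.3},\qquad\Big\|\partial_z\Big(U-\sum_jR_j\Big)\Big\|\lesssim\mu, \label{Usmall}\\
\|(\ii\cX+\nabla^2)U+g(U)-\varphi[U]U\|\lesssim\eps^{2.2}. \label{resid}
\end{gather}
Moreover $|F_j|\lesssim\mu^2$, $|\Omega_j|\lesssim\eps^{2.2}$ and
\begin{equation}
M_jF_j=-\nabla_{x_j}\sum_{k\ne j}W_{jk}(r_{jk})-\frac{\eps^2}L(\nabla_{X_j}\cU)\Big(\frac{x_1}L,\dots,\frac{x_N}L\Big)+O\Big(\frac{\eps^2}{L^2}\Big). \label{force}
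\end{equation}
\end{proposition}

The proof occupies the rest of this section. We use the weights
\[
\rho_j=\ee^{-0.99|x-x_j|},\qquad\rho=\sum_j\rho_j,\qquad\rho_j\rho_k\le\mu\quad(j\ne k).
\]
The function $R_j$ and its derivatives in $x$ and $z$ are $O(\rho_j)$, and $R_j-R_j^0=O(\mu\rho_j)$. If $k^2\ge1-19\delta_0$, then $k>0.99$, and the explicit kernel shows that $(k^2-\nabla^2)^{-1}$ preserves the pointwise bound $O(\rho_j)$. The same is true of $\bL_j(\nu)^{-1}$ for each fixed $0<|\nu|\le18\delta_0$, and of $\cH_j^{-1}$ on $(\ker\cH_j)^\perp$. Indeed, the solution $v$ is bounded in $H^2\subset L^\infty$, so $\bG_jv=O(\rho_j)$ can be moved to the right-hand side.

\subsection{The first correction}

Let $\cD=\ii\sum_j\omega_j\partial_{\theta_j}+\nabla^2$. For $j\ne k$ define real functions $A_{jk},B_{jk}$ and corrections $w_{jk},w_3$ by
\begin{gather*}
\bL_j(\omega_k-\omega_j)(A_{jk},B_{jk})=\bG_j(Q_k,0),\qquad
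w_{jk}=\ee^{\ii\theta_k}A_{jk}+\ee^{\ii(2\theta_j-\theta_k)}B_{jk},\\
w_3=g_3\sideset{}{'}\sum\ee^{\ii(\theta_j+\theta_k-\theta_l)}(\omega_j+\omega_k-\omega_l-\nabla^2)^{-1}(Q_jQ_kQ_l).
\end{gather*}
The prime denotes summation over ordered triples of distinct indices. Then
\begin{equation}
\cD w_{jk}=-g'(R_j^0)(R_k^0+w_{jk}),\qquad\cD w_3=-g_3\sideset{}{'}\sum R_j^0R_k^0\bar R_l^0. \label{weq}
\end{equation}
We have $Q_j^2Q_k\lesssim\mu\rho_j$ and $Q_jQ_kQ_l\lesssim\mu\min(\rho_j,\rho_k,\rho_l)$. Hence
\begin{equation}
|w_{jk}|\lesssim\mu\rho_j,\qquad|w_3|\lesssim\mu\sum_{j\neq k}\min(\rho_j,\rho_k), \label{wb}
\end{equation}
and the same bounds hold for the derivatives in $z$. In particular $\rho|w_3|\lesssim\mu^2$. Since $Q_jQ_k\lesssim q$ and $\min(\rho_j,\rho_k)\le(\mu\rho)^{1/3}$, we also have $\|w_{jk}\|_{H^2}\lesssim q$ and $\|w_3\|_{H^2}\lesssim\mu^{4/3}\le\eps^{1.3}$.

Put $R=\sum R_j$ and $U_1=R+\sum w_{jk}+w_3$. By \eqref{weq} the residual of $U_1$ is
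\[
\cE_1:=(\ii\cX_0+\nabla^2)U_1+g(U_1)-\varphi[U_1]U_1=E_0+\sum_{j\ne k}E_{jk}+E_3-\varphi[U_1]U_1,
\]
where
\begin{align*}
E_0&=g(U_1)-\sum_jg(R_j)-\sum_{j\ne k}g'(R_j)(R_k+w_{jk})-g_3\sideset{}{'}\sum R_jR_k\bar R_l,\\
E_{jk}&=g'(R_j)(R_k+w_{jk})-g'(R_j^0)(R_k^0+w_{jk})+(\ii\cX_0+\nabla^2-\cD)w_{jk},\\
E_3&=g_3\sideset{}{'}\sum\big(R_jR_k\bar R_l-R_j^0R_k^0\bar R_l^0\big)+(\ii\cX_0+\nabla^2-\cD)w_3 .
\end{align*}
The operator $\ii\cX_0+\nabla^2-\cD$ is a derivative in $z$ with coefficients $O(\mu)$. Thus $E_{jk}=O(\mu^2\rho_j)$ and $E_3=O(\mu^2\rho)$, and these terms contain the same harmonics in $\theta$ as $w_{jk}$ and $w_3$.

Let $s_n$, $n\in\mathbb Z^N$, be the Fourier coefficients of $\cE_1$ in $\theta$. By gauge covariance, $s_n=0$ unless $\sum n_j=1$. Let $\Gamma=\{n:\sum n_j=1,\ \sum|n_j|\le17\}$.

\begin{lemma}\label{L:E1}
For admissible $z$ we have $|E_0|+|\cE_1|\lesssim\mu^2\rho$ and
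\begin{gather}
\|s_n\|\lesssim\mu^2,\qquad\|\partial_{x_j}s_n\|\lesssim\mu^{4/3},\qquad\|\partial_{p_j}s_n\|+\|\partial_{\lambda_j}s_n\|\lesssim\mu, \label{sn}\\
\Big\|\cE_1-\sum_{n\in\Gamma}s_n\ee^{\ii n\cdot\theta}\Big\|\lesssim\mu^{7/3}. \label{trunc}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{wb} and the bound $|g'(R)-g'(R_j)|\lesssim\rho\sum_{l\ne j}\rho_l$, we have $g(U_1)=g(R)+\sum g'(R_j)w_{jk}+O(\mu^2\rho)$. So, up to $O(\mu^2\rho)$, the term $E_0$ equals
\[
g(R)-\sum_jg(R_j)-\sum_{j\ne k}g'(R_j)R_k-g_3\sideset{}{'}\sum R_jR_k\bar R_l .
\]
This expression vanishes identically for the cubic part of $g$. The rest of $g$ vanishes to fifth order at zero. Expanding it about $R_j$ in the cell where $\rho_j$ is the largest weight, we get a contribution $O(\rho_j^3\max_{k\ne j}\rho_k^2)=O(\mu^2\rho_j)$. Since $\varphi[U_1]=O(\eps^2L)$, the pointwise bound follows.

This bound remains true on the larger set $|p_j|,|\lambda_j-\omega_j|<2\mu$, $r_{jk}>0.99L-2$, where every derivative of $\cE_1$ in $z$ is $O(1)$ in $L^2$. Difference quotients of second order accuracy with step $\mu^{2/3}$ in $x_j$, and of first order accuracy with step $\mu$ in $p_j$ and $\lambda_j$, now give \eqref{sn}.

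In the cell of $x_j$ the function $h=U_1-R_j$ is $O(\mu^{1/2})$ and also $O((\mu\rho)^{1/3})$. The Taylor polynomial of degree four of $g(R_j+h)$ therefore has remainder $O(\mu^{7/3}\rho^{1/3})$. It is a trigonometric polynomial of degree at most $17$, because $\ee^{-\ii\theta_j}h$ has degree at most $4$. All other terms of $\cE_1$ have degree at most $9$. This proves \eqref{trunc}.
\end{proof}

\subsection{The averaged force}

Let $s^j$ denote the coefficient of $\ee^{\ii\theta_j}$ in $\cE_1$, and define
\begin{equation}
F_j=-\frac2{M_j}\la s^j,\nabla Q_j\ra,\qquad\Omega_j=-\frac2{M'(\omega_j)}\la s^j,\ii Q_j\ra. \label{FO}
\end{equation}
We compute these products up to $O(\mu^{9/4})$; note that $\mu^{9/4}\le\eps^{2.2}$.

Among the terms $E_{kl}$ and $E_3$, only the $E_{kj}$ with $k\neq j$ contain the harmonic $\ee^{\ii\theta_j}$. They contribute $O(\mu^2\int\rho_j\rho_k)=O(\mu^{5/2})$. Any function which is $O(\mu^2\rho)$ contributes $O(\mu^{9/4})$ from outside the ball $\{\rho_j\ge\mu^{1/4}\}$. Inside this ball $\rho_k\le\mu^{3/4}$ for $k\ne j$. Taylor's formula at $R_j$, with $h_k=R_k^0+w_{jk}$, gives there
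\begin{multline*}
E_0=\frac12\sum_{k,l\ne j}g''(R_j^0)(h_k,h_l)+g'(R_j^0)\Big(\sum_{k\ne j}\sum_{l\ne k}w_{kl}+w_3\Big)\\
-\sum_{k\ne j}g'(R_k^0)R_j^0-g_3\sideset{}{'}\sum_{i,k,l}R_i^0R_k^0\bar R_l^0+O(\mu^{9/4}).
\end{multline*}
We have $\ee^{-\ii\theta_j}h_k=(Q_k+A_{jk})\ee^{\ii\vartheta}+B_{jk}\ee^{-\ii\vartheta}$ with $\vartheta=\theta_k-\theta_j$. Hence in the ball the coefficient of $\ee^{\ii\theta_j}$ in $E_0$ equals, up to $O(\mu^{9/4})$,
\begin{equation}
\sum_{k\ne j}\big[C_{jk}+(a_j+b_j)A_{kj}-2g_3Q_k^2Q_j\big], \label{sj}
\end{equation}
where $C_{jk}$ is the mean over $\vartheta$ of $\frac12g''(Q_j)(\ee^{-\ii\theta_j}h_k,\ee^{-\ii\theta_j}h_k)$. The symmetry $\vartheta\to-\vartheta$ shows that $C_{jk}$ is real. Also $C_{jk}=2g_3Q_k^2Q_j+O(\mu^2\rho_j)$ on all of $\R^3$. Thus \eqref{sj} is $O(\mu^2\rho)$ everywhere, and we may integrate it over the whole space. Being real, it does not contribute to $\Omega_j$.

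To find its contribution to $F_j$, put $S_{jk}=(\omega_k-\nabla^2)A_{jk}$ and $v=(Q_k+A_{jk},B_{jk})$. The equations for $A_{jk},B_{jk}$ say that
\[
\bG_jv=\big(S_{jk},\ (2\omega_j-\omega_k-\nabla^2)B_{jk}\big).
\]
Since $g$ is a gradient, the trilinear form $\la g''(Q_j)(\cdot,\cdot),\cdot\ra$ is symmetric. Therefore
\[
\int C_{jk}\nabla Q_j=\frac12\int v\cdot(\nabla\bG_j)v=-\int(\bG_jv)\cdot\nabla v=-\int S_{jk}\nabla Q_k .
\]
Next, $(a_j+b_j)\nabla Q_j=(\omega_j-\nabla^2)\nabla Q_j$ gives $\int(a_j+b_j)A_{kj}\nabla Q_j=\int S_{kj}\nabla Q_j$. On the other hand, $S_{jk}$ is the first component of $\mathbf T(Q_k,0)$, where $\mathbf T$ is symmetric and centered at $x_j$. So $I_{jk}:=I_{\omega_j,\omega_k}(r_{jk})$ satisfies
\[
\nabla_{x_j}I_{jk}=-\nabla_{x_k}I_{jk}=2\int S_{jk}\nabla Q_k .
\]
Comparing with \eqref{W}, we see that the product of \eqref{sj} with $\nabla Q_j$ is exactly $\frac12\nabla_{x_j}\sum_{k\neq j}W_{jk}(r_{jk})$.

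Finally, let $\varphi_0$ be the potential $\varphi$ evaluated on the density $\sum Q_k^2$. Then $\varphi[U_1]U_1=\varphi_0\sum R_k^0+O_{L^2}(\eps^2L\mu^{1/2})$. The main term contributes nothing to $\Omega_j$, and it contributes $-\int Q_j^2\nabla\varphi_0$ to $M_jF_j$. The self-force in this integral vanishes by antisymmetry. Expanding the remaining terms about the centers we obtain \eqref{force}. We have also shown that $|\Omega_j|\lesssim\eps^{2.2}$.

\subsection{The second correction}

Replace each $s^j$ by
\[
\tilde s^j=s^j-F_j\cdot(x-x_j)Q_j+\ii\Omega_j\partial_\omega Q_j,
\]
and put $\tilde s_n=s_n$ for the other $n\in\Gamma$. These functions still satisfy \eqref{sn}, and by \eqref{trunc}
\begin{equation}
\cE_1+\ii(\cX-\cX_0)U_1=\sum_{n\in\Gamma}\tilde s_n\ee^{\ii n\cdot\theta}+O_{L^2}(\mu^{7/3}). \label{src}
\end{equation}
The definition \eqref{FO} means precisely that $\tilde s^j\perp\ker\cH_j$.

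Let $v_n=\ee^{\ii n\cdot\theta}(n\cdot\omega-\nabla^2)^{-1}\tilde s_n$, so that $\cD v_n=-\tilde s_n\ee^{\ii n\cdot\theta}$. For each $j$ we solve
\begin{equation}
(\cD+g'(R_j^0))v_{n,j}=-g'(R_j^0)v_n. \label{hom}
\end{equation}
Suppose first that $n\cdot\theta$ is not $\theta_j$. The substitution $v_{n,j}=\ee^{\ii n\cdot\theta}A+\ee^{\ii(2\theta_j-n\cdot\theta)}\bar B$ leads to an equation for $(A,B)$ with the operator $\bL_j(n\cdot\omega-\omega_j)$. It is invertible, since $0<|n\cdot\omega-\omega_j|\le18\delta_0$ by \eqref{nonres}. If $n\cdot\theta=\theta_j$, we put $v_{n,j}=\ee^{\ii\theta_j}u$ and obtain $\cH_ju=g'(Q_j)(\omega_j-\nabla^2)^{-1}\tilde s^j$. The product of the right-hand side with $Z\in\ker\cH_j$ is $\la\tilde s^j,Z\ra=0$, so there is a unique solution $u\perp\ker\cH_j$. In both cases the source in \eqref{hom} is $O(\mu^2\rho_j)$, and hence $v_{n,j}=O(\mu^2\rho_j)$.

Set
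\[
w_2=\sum_{n\in\Gamma}\Big(v_n+\sum_jv_{n,j}\Big),\qquad U=U_1+w_2 .
\]
The solution operators above, and their derivatives in the $x_j$, are bounded uniformly in $\eps$. So $w_2$ satisfies the bounds \eqref{sn} in $H^2$, and $\|\partial_\theta w_2\|\lesssim\mu^2$. This gives \eqref{Usmall}, and also $\|(\ii\cX+\nabla^2-\cD)w_2\|\lesssim\mu^{7/3}$. By construction,
\[
\Big(\cD+\sum_jg'(R_j^0)\Big)w_2=-\sum_{n\in\Gamma}\tilde s_n\ee^{\ii n\cdot\theta}+\sum_{n\in\Gamma}\sum_{k\ne j}g'(R_k^0)v_{n,j}.
\]
The last sum is $O(\mu^3)$ in $L^2$. So are $g(U)-g(U_1)-\sum_jg'(R_j^0)w_2$ and $\varphi[U]U-\varphi[U_1]U_1$. Together with \eqref{src} this proves \eqref{resid}, and Proposition \ref{P:app} is established.

\section{Localization for exponentially long times}\label{S:loc}

In this section the sign of $W_{jk}$ plays no role. We fix $\tau_*>0$ and assume \eqref{close} with $|X_j^0-X_k^0|>d_{jk}$. Let $z^0=(LX_j^0,\eps V_j^0/2,\omega_j,\theta_j^0)_j$. We fix $0<c\le\min(10^{-3},c_0/2)$ so small that $q(z^0)\lesssim\eps^{1+2c}$. By \eqref{Usmall},
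\begin{equation}
\|\psi(0)-U(z^0)\|\lesssim\eps^{1+2c}. \label{init}
\end{equation}

Let $P_j$, $J_j$ be the operators $P$, $J$ at the frequency $\lambda_j$, conjugated by $T_j$. Put
\[
K_j=J_j-P_j,\qquad\cF=1+\sum_jK_j .
\]
Below, $Z$ in an expression $T_jZ$ runs through the eight basis functions of $\cZ$ at the frequency $\lambda_j$.

\begin{lemma}\label{L:F}
Let $z(t)$ be an admissible $C^1$ curve with $q\le\eps^{1-c/10}$, $|\lambda_j-\omega_j|\le\eps$ and $|\dot z-\cX_0|\lesssim\mu^2$. Then for small $\eps$
\begin{equation}
\|u\|^2\lesssim\la\cF u,u\ra+C\sum_j\|P_ju\|^2,\qquad\|\cF\partial_zU\|\lesssim\mu^{1/2}. \label{coer}
\end{equation}
If $u\in C_tL^2$ solves $\ii\partial_tu+\nabla^2u+\sum_jg'(R_j)u=\Upsilon\in L^1_tL^2$, then
\begin{equation}
\Big|\frac{\dd}{\dd t}\la\cF u,u\ra+2\la\cF u,\ii\Upsilon\ra\Big|\lesssim(q+\mu^2)\|u\|^2+\eps^{1-c/5}\|u\|\sum_j\|P_ju\|. \label{dF}
\end{equation}
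\end{lemma}

\begin{proof}
The operator $\rho_j^{-1}K_j$ is bounded, and by symmetry so is $K_j\rho_j^{-1}$. Let $u_j$ be the restriction of $u$ to the ball $|x-x_j|<L/3$. These balls are disjoint, so
\[
\la\cF u,u\ra=\Big\|u-\sum_ju_j\Big\|^2+\sum_j\la(1+K_j)u_j,u_j\ra+o(1)\|u\|^2 .
\]
The first bound in \eqref{coer} follows from Lemma \ref{L:N}(ii). The derivatives $\partial_zR_j$ lie in $T_j\cZ$, which is annihilated by $1+K_j$. For $k\ne j$ we have $\|K_kT_jZ\|\lesssim\|\rho_k\rho_j\|\lesssim\mu^{1/2}$. With \eqref{Usmall} this gives the second bound.

By approximation it suffices to prove \eqref{dF} for $u\in C_tH^2\cap C^1_tL^2$. By Lemma \ref{L:N}(i) and symmetry, the commutators of $J-P$ with $\nabla$ and $\ii y$ are bounded. Hence $\partial_zK_j$ is bounded. Along $\cX_0$ the map $T_j$ transforms $\ii\partial_tu=\cH u$ into $\ii\partial_tu+\nabla^2u+g'(R_j)u=0$. So Lemma \ref{L:N}(iii) gives
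\[
\la(\cX_0K_j)u,u\ra+2\la K_ju,\ii\nabla^2u+\ii g'(R_j)u\ra+2\la u,\ii g'(R_j)u\ra=0 .
\]
Summing over $j$ we obtain
\[
\frac{\dd}{\dd t}\la\cF u,u\ra+2\la\cF u,\ii\Upsilon\ra=2\sum_{j\ne k}\la J_ju-P_ju,\ii g'(R_k)u\ra+O(\mu^2)\|u\|^2 .
\]
The terms with $J_j$ are $O(\ee^{-\alpha r_{jk}})\|u\|^2=O(q)\|u\|^2$, since $\alpha>\kappa_{jk}$. The bound on $q$ implies $\kappa_{jk}r_{jk}\ge(1-c/10-o(1))L$, and so the decay of $Z$ gives
\begin{equation}
\big\||R_k|^2\,T_jZ\big\|\lesssim\eps^{1-c/5}\qquad(k\ne j). \label{cross}
\end{equation}
This bounds the terms with $P_j$.
\end{proof}

\begin{proposition}\label{P:loc}
There is $c_1>0$ such that for small $\eps$ there is a time $t_1\in(0,L\tau_*/\eps]$ with the following properties. On $[0,t_1]$ the solution exists and has the form $\psi=U(z)+\eta$, where $z(t)$ is an admissible $C^1$ curve, $|z(0)-z^0|\lesssim\eps^{1+2c}$, and
\begin{gather}
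\|\eta\|\le\eps^{1+c},\qquad\|\psi\|_{H^2}\le\eps^{-c/2},\qquad|\lambda_j-\omega_j|\le\eps, \label{boot}\\
|\dot z-\cX(z)|\lesssim\eps^{2+c/2}, \label{mod}\\
\max_j|p_j|\le\eps^{1-c/10},\qquad q\le\eps^{1-c/10},\qquad\int_0^tq\,\dd t'\le c_1L. \label{stop}
\end{gather}
Either $t_1=L\tau_*/\eps$, or one of the inequalities \eqref{stop} is an equality at $t_1$.
\end{proposition}

\begin{proof}
Since $H^2(\R^3)$ is an algebra, \eqref{NLS} has a unique local solution in $C_tH^2\cap C^1_tL^2$, which continues while its $H^2$ norm is bounded. By interpolation, \eqref{boot} implies
\begin{equation}
\|\eta\|_{L^\infty}+\|\eta\|_{H^1}=o(1). \label{Linf}
\end{equation}
We may therefore modify $G'$ at amplitudes above $1+\sup_\omega\|Q_\omega\|_{L^\infty}$ and assume that $g$ has compact support. The solution that we obtain never reaches these amplitudes.

\emph{Decomposition.} We determine $z$ from the $8N$ equations $\la\psi-U(z),\ii T_jZ\ra=0$, that is, $P_j\eta=0$. By \eqref{Usmall}, the matrix $\la\partial_zU,\ii T_jZ\ra$ differs by $o(1)$ from a fixed invertible matrix. The inverse function theorem and \eqref{init} give $z(0)$ with $|z(0)-z^0|+\|\eta(0)\|\lesssim\eps^{1+2c}$. The curve $z(t)$ continues in $C^1$ as long as \eqref{boot} and \eqref{stop} hold, since these bounds keep $z$ inside the admissible set. Let $[0,t_1]$ be the largest initial subinterval of $[0,L\tau_*/\eps]$ on which they hold. We must prove \eqref{mod} and improve \eqref{boot} on this interval.

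Put $\xi=\dot z-\cX(z)$. Then
\begin{equation}
\ii\partial_t\eta+\nabla^2\eta+\sum_jg'(R_j)\eta=-\ii\,\partial_zU\,\xi+\Upsilon_1+\Upsilon_2, \label{eta}
\end{equation}
where $\Upsilon_2=g(U)+g'(U)\eta-g(U+\eta)=O(\min(|\eta|,|\eta|^2))$. By \eqref{tail} and \eqref{Usmall},
\begin{equation}
\Big\|g'(U)-\sum_jg'(R_j)\Big\|_{L^\infty}\lesssim q+\eps^{1.3}. \label{pot}
\end{equation}
Hardy's inequality gives $\|\varphi[\psi]\psi-\varphi[U]U\|\lesssim\eps^2L\|\eta\|$. With \eqref{resid} we get
\[
\|\Upsilon_1\|\lesssim\eps^{2.2}+(q+\eps^{1.3})\|\eta\| .
\]

\emph{The parameters.} Differentiate the relation $\la\eta,\ii T_jZ\ra=0$. The function $(\ii\cX_0+\nabla^2+g'(R_j))T_jZ=-T_j\cH Z$ lies in $\ii T_j\cZ$, so it is orthogonal to $\eta$. Using \eqref{eta} and \eqref{cross} we find
\[
|\xi|\lesssim\eps^{2.2}+(\eps^{1-c/5}+|\xi|)\|\eta\|+\|\eta\|^2 .
\]
This proves \eqref{mod}. It follows that $|\dot\lambda_j|\lesssim\eps^{2+c/2}$ and $|\lambda_j-\omega_j|\lesssim L\eps^{1+c/2}$, which improves the third bound in \eqref{boot}. Lemma \ref{L:F} is now applicable.

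\emph{The $L^2$ bound.} By \eqref{eta}, $\|(\ii\partial_t+\nabla^2)\eta\|\lesssim\eps^{1+c}$. The Strichartz inequality \cite{Caz} gives $\|\eta\|_{L^{8/3}(I;L^4)}\lesssim\eps^{1+c}$ on every interval $I\subset[0,t_1]$ of length at most one. Summing over $O(L/\eps)$ intervals, we get $\int_0^{t_1}\|\Upsilon_2\|\dd t\lesssim L\eps^{1+2c}$. Since $P_j\eta=0$, the quantity $y=\la\cF\eta,\eta\ra^{1/2}$ is comparable with $\|\eta\|$. By \eqref{coer} and \eqref{dF},
\[
\Big|\frac{\dd y^2}{\dd t}\Big|\le2C_1(q+\eps^{1.3})y^2+C\big(\eps^{2.2}+\mu^{1/2}|\xi|+\|\Upsilon_2\|\big)y,
\]
with $C_1$ independent of $\eps$ and $c_1$. If $c_1\le c/(10C_1)$, then $\exp(C_1\int q\,\dd t)\le\eps^{-c/10}$. Gronwall's inequality gives $\|\eta\|\lesssim L\eps^{1+2c-c/10}$, which improves the first bound in \eqref{boot}.

\emph{The $H^2$ bound.} The function $u=\partial_t\psi\in C_tL^2$ solves the equation in Lemma \ref{L:F} with
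\[
\Upsilon=\Big(\sum_jg'(R_j)-g'(\psi)\Big)u+\partial_t(\varphi[\psi]\psi),\qquad
\|\Upsilon\|\lesssim(q+\eps^{1.3})\|u\|+\|\eta\|_{L^4}\|u\|_{L^4},
\]
by \eqref{pot} and Hardy's inequality. By \eqref{NLS}, $u$ is bounded in $H^{-2}$, and therefore $\|P_ju\|\lesssim1$. As before, \eqref{boot} and the Strichartz inequality give $\|u\|_{L^{8/3}(I;L^4)}\lesssim\eps^{-c/2}$. Hence $\int_0^{t_1}\|\eta\|_{L^4}\|u\|_{L^4}\dd t\lesssim L\eps^{c/2}$. For a large constant $C$ the quantity $(\la\cF u,u\ra+C)^{1/2}$ is comparable with $1+\|u\|$, and it is $O(1)$ at $t=0$. Decreasing $c_1$ if necessary, we deduce from \eqref{dF} that
\[
\|\partial_t\psi\|\lesssim\eps^{-c/10}\big(1+L\eps^{-c/5}\big).
\]
By \eqref{NLS} the same bound holds for $\|\psi\|_{H^2}$. This improves the second bound in \eqref{boot}.
\end{proof}

\section{Passage to mechanics and to kinetic theory}\label{S:lim}

On the interval given by Proposition \ref{P:loc} we introduce
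\[
\tau=\frac{\eps t}L,\quad X_j^\eps=\frac{x_j}L,\quad V_j^\eps=\frac{2p_j}\eps,\quad\cW_\eps(X)=\eps^{-2}\sum_{j<k}W_{jk}(L|X_j-X_k|).
\]
By \eqref{force} and \eqref{mod},
\begin{equation}
\frac{\dd X_j^\eps}{\dd\tau}=V_j^\eps+O(\eps),\qquad\frac{M_j}2\frac{\dd V_j^\eps}{\dd\tau}=-\nabla_{X_j}(\cW_\eps+\cU)(X^\eps)+O(1/L). \label{ODE}
\end{equation}
The initial values tend to $(X^0,V^0)$, and initially $\cW_\eps=o(1)$. Along the motion $\cU$ and $\nabla\cU$ are bounded, and $|\nabla\cW_\eps|\lesssim L\eps^{-c/5}$. So the mechanical energy $\mathsf E=\frac14\sum_jM_j|V_j^\eps|^2+\cW_\eps+\cU$ satisfies
\begin{equation}
|\dd\mathsf E/\dd\tau|\lesssim(1+|V^\eps|)/L. \label{en}
\end{equation}

\subsection{Repulsion}

\begin{proof}[Proof of Theorem \ref{Th:main}]
By \eqref{rep} and Lemma \ref{L:W} we have $W_{jk}>0$, $W_{jk}'<0$, and
\[
\sum_{j<k}W_{jk}(r_{jk})\asymp\sum_{j<k}|W'_{jk}(r_{jk})|\asymp q^2 .
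\]
It follows from \eqref{en} that $\mathsf E$ is constant up to $o(1)$. Consequently $X^\eps$ and $V^\eps$ are bounded, and $q\lesssim\eps$. Next, \eqref{ODE} gives the virial identity
\[
\frac{\dd}{\dd\tau}\sum_j\frac{M_j}2X_j^\eps\cdot V_j^\eps=\eps^{-2}\sum_{j<k}r_{jk}|W'_{jk}(r_{jk})|+O(1).
\]
Since $r_{jk}>0.99L$, the measures $\pi^\eps_{jk}=L\eps^{-2}|W_{jk}'(r_{jk})|\,\dd\tau$ have bounded total mass. Hence
\[
\int\cW_\eps\,\dd\tau\asymp\int\frac{q^2}{\eps^2}\,\dd\tau\lesssim\frac1L,\qquad\int_0^{t_1}q\,\dd t=L\int\frac q\eps\,\dd\tau\lesssim\sqrt L .
\]
All the inequalities \eqref{stop} are thus strict, and $t_1=L\tau_*/\eps$. Statement (i) follows from \eqref{Usmall}, \eqref{boot} and \eqref{Linf}.

We identify the limit as in the classical penalty approximation of impacts \cite{BP}. The velocities $V^\eps$ have uniformly bounded variation. Along a subsequence $X^\eps\to\tilde X$ uniformly, $V^\eps\to\tilde V$ pointwise, and $\pi_{jk}^\eps\rightharpoonup\pi_{jk}\ge0$. In the limit $\dd\tilde X/\dd\tau=\tilde V$ and
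\[
\frac{M_j}2\,\dd\tilde V_j=-\nabla_{X_j}\cU\,\dd\tau+\sum_{k\ne j}\frac{\tilde X_j-\tilde X_k}{|\tilde X_j-\tilde X_k|}\,\pi_{jk},\qquad\pi_{jk}=\pi_{kj}.
\]
The bound $q\lesssim\eps$ gives $|\tilde X_j-\tilde X_k|\ge d_{jk}$. Where this inequality is strict, the density of $\pi_{jk}^\eps$ tends to zero locally uniformly, so $\pi_{jk}$ is carried by the times of contact. Since $\cW_\eps\to0$ in $L^1$, the energy $\frac14\sum M_j|\tilde V_j|^2+\cU(\tilde X)$ is constant almost everywhere. It therefore has the same value for all one-sided limits of $\tilde V$.

Up to the first collision time, $\tilde X=X$ by uniqueness for \eqref{Newt}. At that time one pair is in contact and approaches transversally, and $\tilde V$ jumps by a nonnegative impulse along its line of centers. Conservation of energy allows only the zero impulse and the elastic one. The zero impulse would violate $|\tilde X_j-\tilde X_k|\ge d_{jk}$. So the impact is elastic, the pair separates, and \eqref{Newt} holds up to the next collision. By induction $\tilde X=X$ on $[0,\tau_*]$. The limit is thus independent of the subsequence. Away from the collision times the $V^\eps$ are equicontinuous, and (ii) follows.

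Let $\tau$ not be a collision time. Then $q\le\eps^{1+c'}$ for some $c'>0$. Hence $u=\psi-\sum R_j$ satisfies $\|u\|=o(\eps)$ and $\|\nabla u\|=o(1)$, and $\int|R_j||\nabla R_k|=o(\eps)$ for $j\ne k$. Suppose that $|x-x_j|\le L/8$. We integrate by parts the terms $\bar R_k\nabla u$ in the numerator of $\mathsf v(t,x)$ and find that it equals $2M_jp_j+o(\eps)$. The denominator is $M_j+o(1)$. So $\mathsf v/\eps\to V_j(\tau)$ uniformly for such $x$, and (iii) follows from (i) and (ii).
\end{proof}

\subsection{Attraction}

\begin{proof}[Proof of Theorem \ref{Th:sharp}]
Now $\cW_\eps\asymp-q^2/\eps^2$. Put $Y=X_1^\eps-X_2^\eps$ and $V=V_1^\eps-V_2^\eps$, and apply Proposition \ref{P:loc} with $\tau_*=3|X_1^0-X_2^0|/|V_1^0-V_2^0|$. Let $0<c_2<c/10$. Consider the largest initial part of $[0,t_1]$ on which
\begin{equation}
|Y|\ge(1-c_2)d_{12},\qquad\dd|Y|/\dd\tau\le-|V|/2 . \label{fall}
\end{equation}
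On it $\int|V|\,\dd\tau=O(1)$. By \eqref{ODE} and \eqref{en}, the total momentum, the energy and $Y\times V$ change by $o(1)$. Hence $Y\times V=o(1)$, $|V|\ge|V(0)|-o(1)$ and $|V|\asymp1+q/\eps$. In particular $\dd|Y|/\dd\tau=-|V|+o(1)$. So the second inequality in \eqref{fall} stays strict, and the interval ends before $\tau_*$. Moreover $q+|p_j|\lesssim\eps^{1-c_2}$, and
\[
\int q\,\dd t\lesssim\int_{(1-c_2)d_{12}L}^\infty\min\big(1,\ \eps^{-1}\ee^{-\kappa_{12}r}\big)\,\dd r\lesssim1+c_2L,
\]
with constants independent of $c_2$. If $c_2$ is small compared with $c_1$, all the inequalities \eqref{stop} are strict. The interval can therefore end only with $|Y|=(1-c_2)d_{12}$. Closeness in $H^1$ follows from \eqref{Usmall} and \eqref{Linf}.
\end{proof}

\subsection{The Boltzmann equation}

We use two results on identical hard spheres of diameter $\mathsf d$. First, almost every initial state gives a trajectory with finitely many collisions, all binary, non-grazing and at distinct times \cite{Ale}, \cite{GST}. Second, assume \eqref{Bolhyp} and start from the grand canonical ensemble of Section \ref{S:res}. Then for $\mathsf t\le\mathsf t_*$ the rescaled one- and two-particle correlation functions $f_1,f_2$ converge in $L^1$, as $\mathsf d\to0$, to $f(\mathsf t)$ and $f(\mathsf t)\otimes f(\mathsf t)$, where $f$ solves \eqref{Bol}. This is \cite[Theorem 1]{DHM}, which extends the short time theorem of Lanford \cite{Lan}.

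\begin{proof}[Proof of Theorem \ref{Th:Bol}]
Fix $\mathsf d$, and write $\omega_j=1+\delta\hat\omega_j$ with $\hat\omega_j$ uniform in $(-1,1)$. Almost surely the frequencies are nonresonant for every $\delta>0$, the trajectory $(Y_j,V_j)$ of identical spheres is regular on $[0,\mathsf t_*]$, and $\mathsf t$ is not a collision time. Fix such a sample.

In the variables $X=Y/\mathsf d$, $\tau=\mathsf t/\mathsf d$ these spheres have diameter one. There are finitely many collisions and each is transversal. By the implicit function theorem, the trajectory with the same initial state, masses $M_j/2$ and contact distances $d_{jk}$ is also regular for small $\delta$. It has no collision at the time in question, and its state at that time converges as $\delta\to0$ to that of the identical spheres. By Theorem \ref{Th:main}, for each small $\delta$ the field exists on the required interval once $\eps$ is small, and
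\[
\lim_{\delta\to0}\lim_{\eps\to0}\frac{\mathsf d^2}{M(1)}\int\phi\Big(\frac x\ell,\frac{\mathsf v}\eps\Big)|\psi|^2\dd x=\mathsf d^2\sum_j\phi(Y_j(\mathsf t),V_j(\mathsf t))=:\Xi .
\]
By Fatou's lemma, $\liminf_{\delta\to0}\liminf_{\eps\to0}\mathsf P$ is at least the probability that $|\Xi-\iint\phi f(\mathsf t)|<\varsigma$. The first two moments of $\Xi$ are
\[
\int\phi f_1,\qquad\int(\phi\otimes\phi)f_2+\mathsf d^2\int\phi^2f_1 .
\]
As $\mathsf d\to0$ they converge to $\iint\phi f(\mathsf t)$ and to its square. Chebyshev's inequality completes the proof.
\end{proof}

\begin{remark}
The limits in Theorem \ref{Th:Bol} are iterated. A diagonal choice gives a single sequence along which the number of solitons tends to infinity, but we give no explicit relation between this number and $\eps$. For every $\eps$ the field solves the same time-reversible equation, and randomness enters only through the initial data.
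\end{remark}

\begin{remark}
The constants in Theorem \ref{Th:main} deteriorate when two frequencies approach each other, in agreement with the phase-sensitive behavior found in \cite{HL}, \cite{ZY}. Elasticity is a statement about the limit: we do not claim that a collision at a fixed $\eps$ emits no radiation. The proof uses the smoothness of $G$ at zero, and it does not cover the logarithmic nonlinearity of \cite{BF} or magnetic fields.
\end{remark}

\end{document}
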